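\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\G{\Gamma}
\def\L{\Lambda}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{On the conjugacy problem for K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective surface whose fundamental group has an unsolvable conjugacy problem. This group is torsion-free and residually finite. It arises as a fibre product, and the proof rests on a simulation of counter machines by holomorphic maps between compact Riemann surfaces.
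\end{abstract}

\maketitle

\section{Introduction}

A group is {\em K\"ahler} if it is the fundamental group of a compact K\"ahler manifold, for example a smooth complex projective variety. The subject of this article is the conjugacy problem for such groups.

Every finitely presented group is the fundamental group of a closed symplectic $4$-manifold \cite{gompf}, of a compact complex threefold \cite{taubes}, and of an irreducible, possibly singular, projective variety \cite{simpson}. All of the classical unsolvability phenomena therefore occur in those settings. K\"ahler groups are severely constrained \cite{ABCKT}, and the class is not closed under the amalgams and HNN extensions that are normally used to encode a machine. K\"ahler groups can fail to be residually finite \cite{toledo}, and Mihailova's theorem \cite{mihailova} shows that a product of two hyperbolic surface groups has an unsolvable membership problem. But as far as we know, none of Dehn's three problems (word, conjugacy, isomorphism) has been shown to be unsolvable for K\"ahler groups.

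Fibre products are a natural place to look. Miller \cite{miller} found finitely generated fibre products of free groups with unsolvable conjugacy problem, and Baumslag, Bridson, Miller and Short \cite{BBMS} found finitely presented ones in products of hyperbolic groups. Bridson \cite{bridson} recently determined exactly when the conjugacy problem is solvable in a finitely generated subdirect product of two torsion-free hyperbolic groups: the common quotient must have a solvable power problem. Fibre products are also a source of K\"ahler groups with exotic finiteness properties \cite{DPS,BL}. However, the conjugacy problem is solvable in every finitely presented subgroup of a direct product of surface groups \cite{BM,BHMS}, so no K\"ahler subgroup of such a product can serve as an example.

We shall see that the situation changes when the factors are surface-by-surface groups.

\begin{letterthm}\label{t:main}
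There is a smooth complex projective surface $X$ such that the conjugacy problem in $\pi_1X$ is unsolvable. Moreover, $\pi_1X$ is torsion-free and residually finite, and it has a conjugacy class that is not recursive.
\end{letterthm}

Thus there is a loop on $X$ for which no algorithm can decide which other loops are freely homotopic to it. Being finitely presented and residually finite, $\pi_1X$ has a solvable word problem. For such a group, either conjugacy separability or a recursive bound on the length of conjugators would solve the conjugacy problem. This gives the following corollary.

\begin{lettercor}
There is a residually finite K\"ahler group that is not conjugacy separable and whose conjugator length function has no recursive upper bound.
\end{lettercor}

As in \cite{bridson}, a question of conjugacy in a fibre product becomes a question about cosets of centralisers. In that article the relevant centralisers are cyclic, which is why the power problem appears. Here they will project onto the graphs of homomorphisms induced by holomorphic maps, and the problem that appears is a twisted conjugacy problem.

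\begin{letterthm}\label{t:twisted}
There exist compact Riemann surfaces $B$ and $Y$ of genus at least $2$, and non-constant holomorphic maps $f_i,f_i':B\to Y$ $(0\le i\le m)$, such that no algorithm can decide, given $c_0,\dots,c_m\in\pi_1Y$, whether there exists $u\in\pi_1B$ with
$$f'_{i*}(u)=c_i\,f_{i*}(u)\qquad\text{for } i=0,\dots,m.$$
\end{letterthm}

This is a form of the Post correspondence problem, which Carvalho \cite{carvalho} has shown to be unsolvable for free groups. In his setting the homomorphisms can be chosen freely. Ours must all be holomorphic for a single complex structure on $B$. We obtain them from affine maps of the plane, which we use to encode an iteration of the kind introduced by Conway \cite{conway}.

To turn Theorem \ref{t:twisted} into a statement about conjugacy, we branch a product of curves along the graphs of holomorphic maps, in the manner of Atiyah and Kodaira \cite{atiyah,kodaira}. Define a {\em network} to be a finite bipartite graph, without multiple edges or isolated vertices, carrying the following data. The vertices are divided into {\em sources} and {\em targets}. Each vertex $v$ carries a compact Riemann surface $C_v$ of genus at least $2$. Each edge $e=(a,b)$, with source $a$ and target $b$, carries a non-constant holomorphic map $f_e:C_a\to C_b$. We write
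$$Z=\prod_vC_v,\qquad G_v=\pi_1C_v,\qquad G=\prod_vG_v,$$
$$D_e=\{x\in Z\mid x_b=f_e(x_a)\},\qquad H_e=\{g\in G\mid g_b=f_{e*}(g_a)\}.$$
Let $M=Z\smallsetminus\bigcup_eD_e$. The {\em group of the network} is the quotient $A$ of $\pi_1M$ by the squares of all meridians of the $D_e$. We write $K_e$ for the group of the network that consists of the single edge $e$.

\begin{letterthm}\label{t:fibre}
Let $A$ be the group of a network.
\begin{enumerate}
\item The natural map $A\to\prod_eK_e$ is injective. Its image is the fibre product consisting of those tuples whose coordinates have the same image in $G_v$ at each vertex $v$.
\item There are commuting involutions $\mu_e\in A$, one for each edge, with the following property. If $\tilde g_e\in A$ has image $g_e\in G$, then $\prod_e\tilde g_e\mu_e\tilde g_e^{-1}$ is conjugate to $\prod_e\mu_e$ in $A$ if and only if $\bigcap_eg_eH_e\neq\emptyset$.
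\end{enumerate}
\end{letterthm}

Item (1) is reminiscent of Cohen and Falk's embeddings of graphic arrangement groups in direct products \cite{CF}. Conjugacy classes of torsion elements are used to produce pathologies by Leary and Nucinkis \cite{LN}. We remove the torsion at the end of the proof by a variant of Serre's device \cite{serre} for making a finite group action free.

We do not resolve the word problem or the isomorphism problem for K\"ahler groups, and we do not obtain an aspherical example.

Throughout, the homomorphism $f_*$ induced by a map $f$ is specified by choosing a lift $\tilde f$ to universal covers, so that $\tilde f\circ u=f_*(u)\circ\tilde f$ for every deck transformation $u$. The truth of Theorem \ref{t:twisted} does not depend on these choices. Theorem \ref{t:twisted} is proved in Sections \ref{s:machine} and \ref{s:curves}. Theorem \ref{t:fibre} is proved in Section \ref{s:fibre}, which can be read independently. The two are combined in Section \ref{s:proof}.

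\section{A piecewise affine iteration}\label{s:machine}

A {\em counter machine} has finitely many states, one of them initial, finitely many counters that hold non-negative integers, and finitely many instructions. An instruction has a source state, a target state, and one of five actions: increment a counter, decrement a counter, test that a counter is zero, test that a counter is positive, or do nothing. A decrement applies only if the counter is positive, and a test applies only if it is true. The machine {\em stops} when no instruction applies.

The machine is {\em deterministic} if any two instructions with the same source are the two tests on a single counter. It is {\em reversible} if the same is true of any two instructions with the same target.

Minsky \cite{minsky} proved that there is a deterministic counter machine for which the set of initial counter values that lead it to stop is not recursive. Morita \cite{morita} showed how to make such a machine reversible by recording its history. We include the short argument.

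\begin{lemma}\label{l:reversible}
There is a deterministic, reversible counter machine such that the initial state is not the target of any instruction, and the set of initial counter values that lead the machine to stop is not recursive.
\end{lemma}

\begin{proof}
Begin with Minsky's machine. By inserting new states and instructions that do nothing, we may assume that the initial state is not a target and that no state is the target of more than two instructions. Add two counters $h$ and $h'$, initially zero.

For each state $q$ that is the target of two instructions, redirect these instructions to new states $p_0$ and $p_1$, and add the following program. Here $\e\in\{0,1\}$, the states $a_\e,b_\e$ are new, and each dot is a further new state.
\begin{gather*}
p_\e\xrightarrow{h'=0}a_\e,\qquad
a_\e\xrightarrow{h>0}\cdot\xrightarrow{h-}\cdot\xrightarrow{h'+}\cdot\xrightarrow{h'>0}a_\e,\qquad
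a_\e\xrightarrow{h=0}b_\e,\\
b_1\xrightarrow{h+}\cdot\xrightarrow{h>0}b_0,\qquad
b_0\xrightarrow{h'>0}\cdot\xrightarrow{h'-}\cdot\xrightarrow{h+}\cdot\xrightarrow{h>0}b_1,\qquad
b_0\xrightarrow{h'=0}q.
\end{gather*}
The new machine is deterministic and reversible, by inspection. If it enters $p_\e$ with $(h,h')=(n,0)$, then it reaches $b_\e$ with $(0,n)$ and then $q$ with $(2n+\e,0)$, the other counters being unchanged. So it stops on the same inputs as the original machine.
\end{proof}

\begin{proposition}\label{p:theta}
There exist an integer $s\ge1$ and integers $r_i,r_i'$ and $k_i,k_i'\ge1$ $(1\le i\le m)$ with the following properties.
\begin{enumerate}
\item The progressions $r_i+k_i\Z$ are pairwise disjoint.
\item The progressions $r_i'+k_i'\Z$ are pairwise disjoint, and disjoint from $s\Z$.
\item $k_i\ne k_i'$ for some $i$.
\item If $\theta$ is the partial injection of $\Z$ defined by $\theta(r_i+k_it)=r_i'+k_i't$, then the set of $t\in\Z$ for which the forward $\theta$-orbit of $st$ is finite is not recursive.
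\end{enumerate}
\end{proposition}

\begin{proof}
Number the states of the machine in Lemma \ref{l:reversible} as $0,\dots,s-1$, with $0$ initial. Assign distinct primes $p_l$ to the counters. Encode the configuration with state $j$ and counter values $n_l$ as the integer $j+s\prod_lp_l^{n_l}$. An instruction from $j$ to $j'$, concerning the counter with prime $p$, is replaced by the following rules, in which $t$ ranges over $\Z$.
$$
\begin{array}{lrcl}
\text{increment:}& j+st&\mapsto& j'+spt\\
\text{decrement:}& j+spt&\mapsto& j'+st\\
\text{positive test:}& j+spt&\mapsto& j'+spt\\
\text{zero test:}& j+s\rho+spt&\mapsto& j'+s\rho+spt\quad(0<\rho<p)\\
\text{do nothing:}& j+st&\mapsto& j'+st.
\end{array}
$$
Determinism gives (1). Reversibility and the condition on the initial state give (2). The machine has an increment instruction, which gives (3).

Since $\theta$ is injective and $st$ is not in its image, the forward orbit of $st$ never repeats. So this orbit is finite if and only if it leaves the domain of $\theta$. When $st$ encodes an initial configuration, this happens if and only if the machine stops, which proves (4).
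\end{proof}

\section{Twisted conjugacy for holomorphic maps}\label{s:curves}

In this section we prove Theorem \ref{t:twisted}. The idea is to represent an orbit of $\theta$ by a loop in the plane that encircles each point of the orbit in turn.

\subsection{Affine maps and a Fuchsian group}

Let $L=\Z+\Z\sqrt{-1}$. The torus $\C/L$, with a cone point of order $2$ at the origin, is a hyperbolic orbifold. It is therefore the quotient of the unit disc $\D$ by a cocompact Fuchsian group $\G$. The quotient map factors through a holomorphic map $\D\to\C$ that is branched to order $2$ over $L$, and there is an exact sequence
$$1\longrightarrow\Pi\longrightarrow\G\stackrel{\tau}{\longrightarrow}L\longrightarrow1 ,$$
where $\tau(u)$ is the translation of $\C$ covered by $u$.

The strip $\Sigma=\{z\mid-1<\operatorname{Im}z<0\}$ is simply connected and misses $L$. We use it as a basepoint, and we fix a component $\tilde\Sigma$ of its preimage in $\D$. This identifies $\Pi$ with the quotient of $\pi_1(\C\smallsetminus L,\Sigma)$ by the squares of the loops around the punctures. For $u\in\Pi$ and $\lambda\in L$, let $\bar u(\lambda)\in\Z/2$ be the winding number of $u$ about $\lambda$, modulo $2$. The function $\bar u$ has finite support.

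For $n\in\Z$, let $\nu_n\in\Pi$ be the class of the loop that rises vertically from $\Sigma$ towards $n$, makes a small circle around $n$, and returns. The $\nu_n$ are the conjugates of $\nu_0$ by the powers of the lift of $z\mapsto z+1$ that preserves $\tilde\Sigma$. So a word representing $\nu_n$ can be computed from $n$.

Let $d$ be a common multiple of $s$ and all of the $k_i$ and $k_i'$ from Proposition \ref{p:theta}. Let $\L=\tau^{-1}(dL)$, which has finite index in $\G$.

\begin{lemma}\label{l:affine}
Let $r\in\Z$, let $k$ be a positive divisor of $d$, and let $\alpha(z)=(z-r)/k$. Then $\alpha$ lifts to a holomorphic map $\tilde\alpha:\D\to\D$ that is equivariant with respect to a homomorphism $\alpha_*:\L\to\G$ with the following properties.
\begin{enumerate}
\item $\tau(\alpha_*u)=\tau(u)/k$ for all $u\in\L$.
\item If $n=r+kt$ with $t\in\Z$, then $\alpha_*\nu_n=\nu_t$. If $n\not\equiv r \pmod k$, then $\alpha_*\nu_n=1$.
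\item $\overline{\alpha_*u}\,(\lambda)=\bar u(r+k\lambda)$ for all $u\in\Pi$ and $\lambda\in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\alpha^{-1}(L)\subseteq L$ and $\alpha(\Sigma)\subseteq\Sigma$. So $\alpha$ maps $\C\smallsetminus L$ into itself. It sends a small loop around a puncture either to a small loop around a puncture or to a null-homotopic loop. Hence it induces an endomorphism of $\Pi$, and it lifts to a holomorphic map, defined on $\D$ minus a discrete set, that sends $\tilde\Sigma$ into itself. This lift is bounded and non-constant, so it extends to a holomorphic map $\tilde\alpha:\D\to\D$.

If $u\in\L$, then $\tilde\alpha\circ u$ is a lift of $z\mapsto\alpha(z)+\tau(u)/k$, and $\tau(u)/k\in L$. Therefore $\tilde\alpha\circ u=\gamma\circ\tilde\alpha$ for a unique $\gamma\in\G$, and $\tau(\gamma)=\tau(u)/k$. We define $\alpha_*u=\gamma$, which gives a homomorphism satisfying (1).

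On $\Pi$, this homomorphism is the one obtained by applying $\alpha$ to loops. The image of the loop defining $\nu_n$ rises vertically from $\Sigma$ and circles the real number $(n-r)/k$, which gives (2). The winding number of a loop about $r+k\lambda$ equals that of its image about $\lambda$, which gives (3).
\end{proof}

\subsection{Encoding the iteration}

We apply Lemma \ref{l:affine} to the maps
$$
\alpha_0(z)=\frac zs,\qquad\beta_0(z)=\frac{z-s}{s},\qquad
\alpha_i(z)=\frac{z-r_i}{k_i},\qquad\beta_i(z)=\frac{z-r_i'}{k_i'}\qquad(1\le i\le m).
$$

\begin{proposition}\label{p:encode}
For $t\in\Z$, the forward $\theta$-orbit of $st$ is finite if and only if there exists $u\in\L$ with
\begin{equation}\label{e:system}
\beta_{0*}u=\nu_{t-1}\nu_t^{-1}\,\alpha_{0*}u\qquad\text{and}\qquad\beta_{i*}u=\alpha_{i*}u\quad(1\le i\le m).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that the orbit is finite. List it as $st=n_0,n_1,\dots,n_l$, where $n_l$ is not in the domain of $\theta$, and put
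$$u=\nu_{n_0}\nu_{n_1}\cdots\nu_{n_l}.$$
By Proposition \ref{p:theta}(2), the only $n_j$ in $s\Z$ is $n_0$. So Lemma \ref{l:affine}(2) gives $\alpha_{0*}u=\nu_t$ and $\beta_{0*}u=\nu_{t-1}$, and the first equation holds.

Now fix $i\ge1$. Neither $n_l\in r_i+k_i\Z$ nor $n_0\in r_i'+k_i'\Z$ can occur. For $0\le j<l$ and $y\in\Z$, we have $n_j=r_i+k_iy$ if and only if $n_{j+1}=r_i'+k_i'y$; the reverse implication holds because the progressions $r_i'+k_i'\Z$ are pairwise disjoint. It follows that
$$\alpha_{i*}\nu_{n_l}=1,\qquad\beta_{i*}\nu_{n_0}=1,\qquad\alpha_{i*}\nu_{n_j}=\beta_{i*}\nu_{n_{j+1}}\quad(0\le j<l).$$
Multiplying these in order gives $\alpha_{i*}u=\beta_{i*}u$.

Conversely, suppose that $u$ satisfies (\ref{e:system}). Choosing $i$ with $k_i\ne k_i'$ and applying Lemma \ref{l:affine}(1), we see that $\tau(u)=0$. So $u\in\Pi$, and we may take winding numbers.

Let $\delta_t$ be the indicator function of $\{t\}$. By Lemma \ref{l:affine}(3), the first equation gives
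$$\bar u(s+s\lambda)+\delta_{t-1}(\lambda)=\bar u(s\lambda)+\delta_t(\lambda)\qquad(\lambda\in L).$$
This says that the function $\lambda\mapsto\bar u(s\lambda)+\delta_t(\lambda)$ is invariant under $\lambda\mapsto\lambda+1$. It has finite support, so it vanishes. In particular $\bar u(st)=1$.

The remaining equations give $\bar u(\theta(n))=\bar u(n)$ for every $n$ in the domain of $\theta$. So the forward orbit of $st$ lies in the finite support of $\bar u$.
\end{proof}

\subsection{Proof of Theorem \ref{t:twisted}}

Let $\phi=(\alpha_{i*})$ and $\psi=(\beta_{i*})$, regarded as homomorphisms $\L\to\G^{m+1}$. By Propositions \ref{p:theta} and \ref{p:encode}, the set
$$R=\{\psi(u)\phi(u)^{-1}\mid u\in\L\}\subseteq\G^{m+1}$$
is not recursive.

Choose a torsion-free subgroup of finite index $\G_0<\G$. Let $\L_0$ consist of those $u\in\L\cap\G_0$ for which $\phi(u)$ and $\psi(u)$ lie in $\G_0^{m+1}$; this subgroup has finite index in $\G$. The quotients $B=\L_0\backslash\D$ and $Y=\G_0\backslash\D$ are compact Riemann surfaces of genus at least $2$. The maps $\tilde\alpha_i$ and $\tilde\beta_i$ descend to non-constant holomorphic maps $f_i,f_i':B\to Y$.

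The theorem asserts that the set $R_0=\{\psi(u)\phi(u)^{-1}\mid u\in\L_0\}$ is not recursive in $\G_0^{m+1}$. If it were, then it would be recursive in the finite-index overgroup $\G^{m+1}$. But
$$R=\bigcup_v\psi(v)\,R_0\,\phi(v)^{-1},$$
where $v$ runs over a finite set of representatives for $\L/\L_0$. So $R$ would be recursive, a contradiction. \qed

\section{The group of a network}\label{s:fibre}

In this section we prove Theorem \ref{t:fibre}. A {\em meridian} of a divisor is the boundary of a small transverse holomorphic disc at a general point, joined to the basepoint by a path.

We use some standard facts about a non-empty Zariski open subset $V$ of a smooth connected variety $V'$. The map $\pi_1V\to\pi_1V'$ is onto. Its kernel is generated by the meridians of the irreducible divisors in $V'\smallsetminus V$. Any two meridians of the same irreducible divisor are conjugate.

\subsection{A single edge}

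Let $e=(a,b)$ be an edge, and let $U_e$ be the kernel of $K_e\to G_a\times G_b$. The group $G$ acts on the set of $U_e$-conjugacy classes in $U_e$ through its projection to $G_a\times G_b=K_e/U_e$.

\begin{lemma}\label{l:edge}
Let $p\in C_b$, and let $O$ be the quotient of $\pi_1(C_b\smallsetminus\{p\})$ by the normal closure of the square of a loop around $p$.
\begin{enumerate}
\item There is an exact sequence $1\to O\to K_e\to G_a\to1$.
\item $U_e=\ker(O\to G_b)$, and this is a free product of groups of order $2$, one for each lift of $p$ to the universal cover $\tilde C_b$.
\item As a $G$-set, the set of $U_e$-conjugacy classes of involutions in $U_e$ is isomorphic to $G/H_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of the graph of $f_e$ in $C_a\times C_b$ is a fibre bundle over $C_a$ with fibre $C_b\smallsetminus\{p\}$. Since $\pi_2C_a=0$, the fundamental group of the fibre injects. The monodromy preserves the conjugacy class of the loop around $p$. So the square of this loop has the same normal closure in the fibre group as in the whole group, and (1) follows.

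The kernel of $\pi_1(C_b\smallsetminus\{p\})\to G_b$ is the fundamental group of the plane $\tilde C_b$ with the lifts of $p$ removed. This is freely generated by loops around the punctures, one for each, and (2) follows.

Each involution in $U_e$ is conjugate to the generator of exactly one of these free factors. The preimage of the graph of $f_e$ in $\tilde C_a\times\tilde C_b$ is the disjoint union of the graphs of the maps $\gamma\circ\tilde f_e$, with $\gamma\in G_b$. Each of these graphs meets a fibre $\{x\}\times\tilde C_b$ in one point. So taking meridians gives a bijection from the set of these graphs to the set of conjugacy classes of involutions in $U_e$. The bijection is equivariant for the deck group $G_a\times G_b$. This group acts transitively on the graphs, and the stabiliser of the graph of $\tilde f_e$ is $\{(u,f_{e*}u)\mid u\in G_a\}$. This proves (3).
\end{proof}

\subsection{Meridians of different edges commute}

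Let $A$ be the group of a network. Let $N_e\lhd A$ be the subgroup generated by the meridians of $D_e$. The kernel $N$ of the epimorphism $A\to G$ is generated by the $N_e$.

For a vertex $v$, consider the projection $Z\to\prod_{w\neq v}C_w$. The divisors $D_e$ with $v\notin e$ are pulled back from the base, and those with $v\in e$ are finite branched covers of the base. Let $V_v$ be the set of points of the base that avoid the divisors of the first kind, and over which the divisors of the second kind are unramified and pairwise disjoint. There are no multiple edges, so $V_v$ is a non-empty Zariski open set. The part $M_v$ of $M$ that lies over $V_v$ is a fibre bundle over $V_v$.

Choose a basepoint $x\in\bigcap_vM_v$. Let $F_v$ be the fibre of $M_v$ through $x$, which is a copy of $C_v$ with finitely many punctures. Let $R_v<A$ be the image of $\pi_1F_v$.

\begin{lemma}\label{l:commute}
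If $e\neq e'$, then $[N_e,N_{e'}]=1$.
\end{lemma}

\begin{proof}
The image of $\pi_1F_v$ is normal in $\pi_1M_v$, and $\pi_1M_v\to\pi_1M$ is onto. So $R_v$ is normal in $A$. If $v$ is an endpoint of $e$, then one of the punctures of $F_v$ lies on $D_e$, and a loop around it is a meridian of $D_e$. Hence $N_e\subseteq R_v$.

Suppose that $v$ and $w$ are distinct and not adjacent. Then none of the equations defining the divisors involves both $x_v$ and $x_w$. So the set of points of $M$ that agree with $x$ in all the other coordinates is the product $F_v\times F_w$. It follows that $[R_v,R_w]=1$.

Distinct edges have distinct sources or distinct targets. Two sources are never adjacent, and neither are two targets. So we can choose $v\in e$ and $w\in e'$ that are distinct and not adjacent.
\end{proof}

The inclusion $M\subset Z\smallsetminus D_e$, followed by the projection to $C_a\times C_b$, induces a homomorphism $\rho_e:A\to K_e$. It maps $N_e$ into $U_e$, and it kills $N_{e'}$ for all $e'\ne e$.

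\begin{lemma}\label{l:iso}
The restriction $\rho_e:N_e\to U_e$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $b$ be the target of $e$. The fibre $F_b$ has exactly one puncture for each edge at $b$. Let $p$ be the puncture on $D_e$. Kill the squares of the loops around all the punctures in $\pi_1F_b$, and let $W$ be the kernel of the map from the resulting group to $G_b$.

As in Lemma \ref{l:edge}(2), $W$ is a free product of groups of order $2$, one for each lift of a puncture to $\tilde C_b$. Write $W=W_1*W_2$, where $W_1$ is the free product of the factors belonging to lifts of $p$. Filling in the other punctures induces an isomorphism $W/\<\!\<W_2\>\!\>\cong U_e$. So the composition
$$W_1\longrightarrow N_e\stackrel{\rho_e}{\longrightarrow}U_e$$
is an isomorphism. It remains to show that $W_1\to N_e$ is onto.

The monodromy of $M_b\to V_b$ fixes the puncture $p$, and $\pi_1M_b$ maps onto $A$. So every meridian of $D_e$ in $A$ is the image of a $\pi_1F_b$-conjugate of the loop around $p$. Such a conjugate is a loop around a lift of $p$, so it is conjugate in $W$ to a generator of $W_1$. Thus $N_e$ is the image of the normal closure of $W_1$ in $W$. The image of $W_2$ lies in the subgroup generated by the $N_{e'}$ with $e'\ne e$, so it centralises $N_e$ by Lemma \ref{l:commute}. Hence $N_e$ is the image of $W_1$.
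\end{proof}

\subsection{Proof of Theorem \ref{t:fibre}}

By Lemmas \ref{l:commute} and \ref{l:iso}, the map $\rho=(\rho_e):A\to\prod_eK_e$ sends $N$ isomorphically onto $\prod_eU_e$. In particular
\begin{equation}\label{e:product}
N=\prod_eN_e\qquad\text{is a direct product.}
\end{equation}
Every vertex lies on an edge, so $\ker\rho\subseteq N$, and hence $\rho$ is injective. Its image lies in the fibre product, contains $\prod_eU_e$, and maps onto $G$. This proves (1).

By Lemmas \ref{l:edge}(3) and \ref{l:iso}, the $N_e$-conjugacy classes of involutions in $N_e$ are indexed $G$-equivariantly by $G/H_e$. Choose $\mu_e\in N_e$ in the class indexed by the trivial coset. Then $\tilde g_e\mu_e\tilde g_e^{-1}$ lies in the class indexed by $g_eH_e$.

Let $\tilde y\in A$ have image $y\in G$. By (\ref{e:product}), the elements
$$\prod_e\tilde g_e\mu_e\tilde g_e^{-1}\qquad\text{and}\qquad\tilde y\Big(\prod_e\mu_e\Big)\tilde y^{-1}$$
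are conjugate in $N$ if and only if $g_eH_e=yH_e$ for every $e$. Letting $\tilde y$ range over $A$ proves (2). \qed

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Choice of network}

Let $B$, $Y$, $f_i$ and $f_i'$ be as in Theorem \ref{t:twisted}. Our network has two sources $a$ and $a'$, each carrying $B$. It has targets $b_0,\dots,b_m$ carrying $Y$, and one further target $b_*$ carrying $B$. Every source is joined to every target. The edge $(a,b_i)$ carries $f_i$, the edge $(a',b_i)$ carries $f_i'$, and the two edges at $b_*$ carry the identity map. Let $A$ be the group of this network, and put $\mu=\prod_e\mu_e$.

\begin{proposition}\label{p:A}
The conjugacy class of $\mu$ in $A$ is not recursive.
\end{proposition}

\begin{proof}
Let $c_0,\dots,c_m\in\pi_1Y$ be given. For $e=(a,b_i)$, let $g_e\in G$ have coordinate $c_i$ at $b_i$ and trivial coordinates elsewhere. For all other edges let $g_e=1$. An element $y\in G$ lies in $\bigcap_eg_eH_e$ if and only if
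$$y_a=y_{b_*}=y_{a'}\qquad\text{and}\qquad c_i\,f_{i*}(y_a)=y_{b_i}=f'_{i*}(y_{a'})\quad(0\le i\le m).$$
So this intersection is non-empty exactly when the equations in Theorem \ref{t:twisted} have a solution. By fixing lifts to $A$ of the generators of $G$, we can compute words for lifts $\tilde g_e$ from words for the $c_i$. The proposition now follows from Theorems \ref{t:twisted} and \ref{t:fibre}(2).
\end{proof}

\begin{lemma}\label{l:rf}
The group $A$ is residually finite and virtually torsion-free.
\end{lemma}

\begin{proof}
By Theorem \ref{t:fibre}(1), it is enough to prove this for each $K_e$. In Lemma \ref{l:edge}(1), $O$ is a cocompact Fuchsian group. So its torsion-free characteristic subgroups of finite index have trivial intersection. Let $T$ be such a subgroup.

The group $K_e/T$ is an extension of a surface group by the finite group $O/T$. The centraliser of $O/T$ has finite index, and it is a central extension of a surface group by a finite abelian group. The class of this extension is multiplied by the degree when one passes to a finite cover of the surface, so the extension splits over a subgroup of finite index. Hence $K_e$ has a subgroup of finite index that meets $O$ in $T$. This subgroup is torsion-free. As $T$ varies, and since $G_a$ is residually finite, we deduce that $K_e$ is residually finite.
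\end{proof}

Fix a torsion-free normal subgroup of finite index $A_0\lhd A$, and let $\Phi=A/A_0$.

\subsection{A projective surface on which $\Phi$ acts}

We use the Lefschetz hyperplane theorem in the following form \cite[Part II, Sections 1.2 and 5.1]{GM}. If $V\subset\mathbb{P}^n$ is a smooth connected quasi-projective variety of dimension at least $3$, and $H$ is a generic hyperplane, then $V\cap H$ is connected and $\pi_1(V\cap H)\to\pi_1V$ is an isomorphism.

\begin{lemma}\label{l:snc}
The divisor $\bigcup_eD_e$ has simple normal crossings outside a subvariety of codimension at least $3$ in $Z$.
\end{lemma}

\begin{proof}
Each $D_e$ is smooth. Any three edges of a bipartite graph without multiple edges form a forest. On $D_e$, each of the two coordinates belonging to $e$ determines the other up to finitely many choices. Removing leaves one at a time, we see that the intersection of any three of the $D_e$ has codimension at least $3$.

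Two divisors whose edges have different targets meet transversely. If $e=(v,b)$ and $e'=(w,b)$ have the same target, then $D_e$ and $D_{e'}$ are transverse except where $x_v$ is a critical point of $f_e$ and $x_w$ is a critical point of $f_{e'}$. At such points, all of $x_v$, $x_w$ and $x_b$ are confined to finite sets.
\end{proof}

\begin{proposition}\label{p:surface}
There is a smooth projective surface $S_0$ with a holomorphic action of $\Phi$ such that $\pi_1S_0=A_0$, and $A$ is the group of all lifts of this action to the universal cover $\tilde S_0$.
\end{proposition}

\begin{proof}
Embed $Z$ in a projective space, and let $S$ be a generic linear section of dimension $2$. By Bertini's theorem and Lemma \ref{l:snc}, $S$ is smooth and the curves $S\cap D_e$ form a divisor with simple normal crossings. By the Lefschetz theorem, $\pi_1(S\cap M)\to\pi_1M$ is an isomorphism. It sends meridians to meridians, so $A$ is the quotient of $\pi_1(S\cap M)$ by the squares of the meridians.

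Consider the covering of $S\cap M$ defined by the epimorphism $\pi_1(S\cap M)\to\Phi$. Near a smooth point of the divisor, the local fundamental group has image $\Z/2$ in $A$. Near a crossing it has image $(\Z/2)^2$, by (\ref{e:product}). These finite groups inject into $\Phi$, because $A_0$ is torsion-free. So in suitable local coordinates, each component of the covering has the form
$$(z,w)\mapsto(z^2,w)\qquad\text{or}\qquad(z,w)\mapsto(z^2,w^2).$$
The covering therefore extends to a compact complex manifold $S_0$, with an action of $\Phi$ and a finite holomorphic map to $S$. The pull-back of an ample line bundle under a finite map is ample, so $S_0$ is projective.

The meridians of the curves that we have added are exactly the squares of the meridians in $\pi_1(S\cap M)$. So $\pi_1S_0=A_0$, and the part of $\tilde S_0$ that lies over $S\cap M$ is the regular covering of $S\cap M$ with group $A$. Its deck transformations extend to $\tilde S_0$, and they are the lifts of the elements of $\Phi$.
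\end{proof}

\subsection{Removing the torsion}

Choose a closed orientable surface group $\pi$ of genus at least $2$ and an epimorphism $\pi\to\Phi$ that sends a standard generator $\gamma$ to the image of $\mu$. This is possible because a surface group of genus $g$ maps onto a free group of rank $g$, with $\gamma$ going to a basis element. The element $\gamma$ is primitive in homology, so it is not a proper power. Hence $C_\pi(\gamma)=\<\gamma\>$.

Realise $\pi$ as the fundamental group of a compact Riemann surface, and let $E$ be the covering of this curve corresponding to $\ker(\pi\to\Phi)$. Then $\Phi$ acts freely on $E$, so $(S_0\times E)/\Phi$ is a smooth projective threefold. By Proposition \ref{p:surface}, its fundamental group is the fibre product
$$P=\{(g,h)\in A\times\pi\mid g\text{ and }h\text{ have the same image in }\Phi\}.$$
Let $X$ be a generic hyperplane section of this threefold. It is a smooth projective surface with $\pi_1X\cong P$.

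The group $P$ is an extension of $\pi$ by $A_0$, so it is torsion-free. It is a subgroup of $A\times\pi$, so it is residually finite by Lemma \ref{l:rf}. It remains to show that the conjugacy class of $(\mu,\gamma)$ in $P$ is not recursive.

Let $g\in A$ have the same image in $\Phi$ as $\mu$. We claim that $(g,\gamma)$ is conjugate to $(\mu,\gamma)$ in $P$ if and only if $g$ is conjugate to $\mu$ by an element of $A_0$. One implication is clear, since $A_0\times\{1\}<P$. For the other, any conjugator in $P$ has second coordinate $\gamma^j$ for some $j$. Its first coordinate therefore lies in $A_0\mu^j$, and $\mu^j$ commutes with $\mu$. This proves the claim.

Now suppose that the conjugacy class of $(\mu,\gamma)$ in $P$ were recursive. Fix representatives $v_1,\dots,v_n$ for $A/A_0$. By the claim, an element $g\in A$ is conjugate to $\mu$ if and only if, for some $i$, the pair $(v_i^{-1}gv_i,\gamma)$ lies in $P$ and is conjugate in $P$ to $(\mu,\gamma)$. Since $P$ has finite index in $A\times\pi$, we can decide membership of $P$ and rewrite its elements as words in its generators. So we could decide whether $g$ is conjugate to $\mu$ in $A$. This contradicts Proposition \ref{p:A}, and completes the proof. \qed

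\end{document}
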